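# An asymptotic formula for the number of minimally $d$-rigid graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gruda and Peled determined the number of minimally $d$-rigid graphs on $n$ labelled vertices up to a factor $e^{o(n)}$. We determine it up to a factor $1+o(1)$, with an explicit constant, for every fixed $d\ge2$. The main step proves their conjecture that a random graph with $dn-\binom{d+1}2$ edges and minimum degree at least $d+1$ is $d$-rigid with probability tending to one. We also show that almost every graph satisfying Maxwell's counting conditions is minimally $d$-rigid, and prove a local limit theorem for the size of the core.

## 1. Results

Fix $d\ge2$. *Rigid* means generically rigid in $\mathbb R^d$. The *core* of a graph is its largest subgraph of minimum degree at least $d+1$. We write *whp* for "with probability tending to one". Put
$$D=\binom{d+1}2,\qquad m_n=dn-D .$$
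Let $\mathcal M_n$ be the set of minimally rigid graphs on $[n]$. Let $\mathcal G_{n,m}$ be the set of graphs on $[n]$ with $m$ edges and minimum degree at least $d+1$.

Write $\pi_j(z)=\mathbb P(\operatorname{Poi}(z)\ge j)$. A $\operatorname{Poi}(z)$ variable conditioned to be at least $d+1$ has mean $\rho(z)=z\pi_d(z)/\pi_{d+1}(z)$, which increases strictly from $d+1$ to $\infty$. Define $\lambda$ by $\rho(\lambda)=2d$, and set
$$\alpha=\frac{\lambda}{2d},\qquad \mu=d(1-\alpha),\qquad \kappa=\frac{e^{-\lambda/2}}{d!\,(1-\alpha)} .$$

### Previous results

The best previous estimate that I know of, even for $d=2$, is due to Gruda and Peled [GP, Theorem 1.1]:
$$|\mathcal M_n|=\kappa^n n^{dn}e^{o(n)} .$$
They showed that the core size of a uniform element of $\mathcal M_n$, divided by $n$, is exponentially concentrated around $\alpha$. They also showed that a uniform element of $\mathcal G_{n,m_n}$ is rigid with probability $e^{-o(n)}$, and conjectured that this probability is $1-o(1)$.

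Their work builds on Peled [Pe], who located the independence threshold of $G(n,c/n)$ and computed the rigidity rank of sparse random graphs up to an additive $o(n)$. The threshold for $d=2$ is due to Kasiviswanathan, Moore and Theran [KMT].

### New results

Call a graph on $[n]$ *tight* if it has $m_n$ edges and every set of $k\ge d$ vertices spans at most $m_k$ edges. Every minimally rigid graph is tight. The converse is Laman's theorem for $d=2$, and is false for $d\ge3$.

**Theorem 1.** *For every fixed $d\ge2$, the following hold as $n\to\infty$.*

*(a) The number of minimally rigid graphs is*
$$|\mathcal M_n|=(1+o(1))\,C_d\,\kappa^n\,n^{\,dn-\binom{d+1}2-\frac12},\qquad C_d=\frac{\lambda^{D-1/2}}{\sqrt\pi}\exp\Big(-\frac{3d^2}4-\frac\lambda2-\frac{\lambda^2}{16}\Big).$$

*(b) The number of tight graphs satisfies the same formula. Hence almost every tight graph is minimally rigid.*

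*(c) Let $\tau^2=\alpha(1-\alpha)/(1-\mu)$. Uniformly in $k$, the core of a uniform element of $\mathcal M_n$ has $k$ vertices with probability*
$$\frac1{\sqrt{2\pi\tau^2n}}\Big(e^{-(k-\alpha n)^2/(2\tau^2n)}+o(1)\Big).$$

For $d=2$, $\kappa\approx0.3976$ and $C_2\approx0.055$. The proof gives no explicit rate for the $o(1)$ terms. Its main ingredient is the Gruda–Peled conjecture, in a stronger form.

**Theorem 2.** *If $m=dn+o(n)$, then a uniform element of $\mathcal G_{n,m}$ whp has rigidity rank exactly $\min(m,m_n)$. In particular, a uniform element of $\mathcal G_{n,m_n}$ is whp minimally rigid.*

Let $c_d=\lambda/\pi_d(\lambda)$. The *$((d+1)+d)$-core* is obtained from the core by repeatedly adding vertices with at least $d$ neighbours in the current set. One step of our proof, combined with [Pe], gives the following statement. It was conjectured by Lew, Nevo, Peled and Raz [LNPR] (see [Pe, §1]), and was known for $d=2$ [KMT].

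**Corollary 3.** *For fixed $c>c_d$, the core and the $((d+1)+d)$-core of $G(N,c/N)$ whp induce rigid graphs.*

### Method

Suppose that a non-rigid graph has a large maximal set $K$ of mutually rigid vertices. After pinning $K$, there is an infinitesimal motion that moves every other vertex. By genericity, this motion imposes a linear relation on the stresses at each boundary vertex of $K$. Section 3 shows that a locally tree-like graph with suitable edge counts cannot accommodate all these relations. Section 4 verifies the hypotheses for random cores. A switching argument in Section 5 then gives the exact rank, and Section 6 carries out the enumeration.

## 2. Quoted results

For $S\subseteq V(G)$, let $e(S)$ be the number of edges inside $S$, and let $E_S$ be the set of edges with at least one end in $S$.

### Rigidity

For $p:V\to\mathbb R^d$, the rigidity matrix $R(G,p)$ maps $\xi\in(\mathbb R^d)^V$ to $(\langle p_u-p_v,\xi_u-\xi_v\rangle)_{uv\in E}$. The *rank* of $G$ is the rank of this matrix at a generic $p$. For a graph on $n\ge d$ vertices the rank is at most $m_n$, with equality exactly when $G$ is rigid.

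A graph is *independent* if its rank is $|E|$. A *circuit* is a minimal dependent edge set. The *closure* $\operatorname{cl}(G)$ is the graph of all pairs whose addition does not raise the rank. Thus $G$ is rigid exactly when $\operatorname{cl}(G)$ is complete.

We use two standard facts [Wh].

* For a complete graph on at least $d+1$ generic points, the kernel of the rigidity matrix consists of the restrictions of infinitesimal isometries of $\mathbb R^d$.
* Adding a vertex of degree $j\le d$ raises the rank by $j$. In particular, circuits have minimum degree at least $d+1$.

A graph that equals its closure and has minimum degree at least $d(d+1)$ has a vertex whose neighbours form a clique. This is [PP, Lemma 2.2], extracted from work of Villányi [Vi]. Induced subgraphs of a closed graph are closed, and a graph with $\varepsilon n^2$ edges has an induced subgraph of minimum degree at least $\varepsilon n$. So for fixed $\varepsilon>0$ and large $n$,
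$$|E(\operatorname{cl}(G))|\ge\varepsilon n^2\quad\Longrightarrow\quad \operatorname{cl}(G)\text{ has a clique of size at least }\varepsilon n. \tag{1}$$

### Counting cores

Let $f(z)=\sum_{j\ge d+1}z^j/j!$. Suppose that $2m/n\to r\in(d+1,\infty)$, and let $\rho(z)=2m/n$. Let $Y$ be $\operatorname{Poi}(z)$ conditioned to be at least $d+1$. Put $\sigma^2=\operatorname{Var}Y$ and $\nu=\mathbb E[Y(Y-1)]/\mathbb EY$. Pittel and Wormald [PW, Theorem 2] proved that
$$|\mathcal G_{n,m}|\sim\frac{(2m-1)!!\,f(z)^n}{z^{2m}\sqrt{2\pi n\sigma^2}}\;e^{-\nu/2-\nu^2/4}. \tag{2}$$
In particular,
$$|\mathcal G_{n,m}|=n^me^{n\Phi(r)+o(n)},\qquad \Phi(r)=\frac r2\log\frac re+\log f(z)-r\log z\quad\text{at }z=\rho^{-1}(r). \tag{3}$$
Put $b=e^{\Phi(2d)}$. This is the constant $b_d$ of [GP].

The Poisson recurrence gives
$$(d+1)\mathbb P(Y=d+1)=\rho(z)-z,\qquad \mathbb E[Y(Y-1)]=z\rho(z)+d(\rho(z)-z).$$
At $z=\lambda$ we therefore have
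$$\nu=d+\lambda/2,\qquad \sigma^2=2d(1-\mu). \tag{4}$$
Thus $\mu<1$, that is, $\alpha>1-1/d$. We also note that $\rho(z)/z=1+z^d/(d!f(z))$ is decreasing in $z$.

### Cores of binomial random graphs

Fix $c\ge c_d$, and let $z$ be the largest root of $z=c\pi_d(z)$. Then $z\ge\lambda$, with equality for $c=c_d$. The core of $G(N,c/N)$ whp has $(\pi_{d+1}(z)+o(1))N$ vertices and average degree $\rho(z)+o(1)$. Given its vertex set and its number of edges, it is uniform among graphs of minimum degree at least $d+1$. See [PSW], [JL] and [GP, §2.2].

### Mantles

A *mantle* is an acyclic digraph on $[n]$ in which the vertices $1,\dots,k$ have out-degree $0$ and all others have out-degree $d$. Let $W(k,n)$ be the number of mantles. We use three results of [GP].

**(M1)** [GP, §4]. The number of graphs in $\mathcal M_n$ whose core has $k>0$ vertices is $\binom nkW(k,n)$ times the number of rigid graphs in $\mathcal G_{k,m_k}$.

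**(M2)** [GP, Theorem 1.3]. Uniformly for $d\le k\le n$,
$$W(k,n)=\binom nd^{n-k}e^{-nJ(k/n)+o(n)}.$$
Here $J(x)=0$ for $x\ge1-1/d$, and otherwise
$$J(x)=d-1-dx+(d-1)x\log\frac{dx}{d-1}-(1-x)\log(d(1-x)).$$

**(M3)** [GP, §4]. Let $H(x)=-x\log x-(1-x)\log(1-x)$. The continuous function
$$F(x)=H(x)+x\log(bx^d)-(1-x)\log d!-J(x)$$
has its unique maximum on $[0,1]$ at $x=\alpha$, and $F(\alpha)=\log\kappa$.

## 3. Cliques in the closure

This section is deterministic. We consider sequences of $n$-vertex graphs $G=(V,E)$ of minimum degree at least $d+1$, with $n\to\infty$. In the following conditions, $C\ge1$ and $\varepsilon_0\in(0,1)$ are constants.

* **(P1)** $\sum_v\deg(v)^2\le Cn$.
* **(P2)** Every nonempty $S$ with $|S|\le\varepsilon_0n$ satisfies $e(S)<\frac65|S|$ and $|E_S|\ge d|S|$.
* **(P3)** For every fixed $g$, there are $o(n)$ cycles of length at most $g$.
* **(P4)** $|E|=dn+o(n)$. Moreover, for every $\gamma>0$ there is $\delta>0$ such that, for large $n$,
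$$e(S)\le d|S|-\delta n\qquad\text{whenever }\gamma n\le|S|\le(1-\gamma)n .$$

By Cauchy–Schwarz, (P1) implies
$$|E_S|\le\sqrt{Cn|S|}\qquad\text{for all }S\subseteq V. \tag{5}$$

We will show that, under these conditions, a graph whose closure contains a clique of linear size is rigid.

### 3.1 A nullity bound

The next proof combines a lower bound on a determinant with a comparison of moments, as in Lück's approximation theorem [Lü]. Related local estimates of rank appear in [BLS] and [Pe].

**Lemma 4.** *For all $L\ge1$ and $\varepsilon>0$ there is $g$ with the following property. Let $\vec H$ be an orientation of a graph with $M$ edges, maximum degree at most $L$, and no cycle of length at most $g$. Let $Q$ be a real matrix with rows and columns indexed by the edges. Suppose that $|Q_{ee'}|\le L$, and that $Q_{ee'}=0$ unless the head of $e$ is the tail of $e'$. Then*
$$\dim\ker(I+Q)\le\varepsilon M .$$

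*Proof.* The absolute row and column sums of $Q$ are at most $L^2$, so $\|Q\|\le L^2$. For complex $\zeta$ with $|\zeta|=1$, the matrix $P_\zeta=(I+\zeta Q)^*(I+\zeta Q)$ therefore has spectrum in $[0,\Lambda]$, where $\Lambda=(1+L^2)^2$.

We claim that $\operatorname{tr}P_\zeta^j$ does not depend on $\zeta$ when $2j\le g$. Expand it into traces of words. A word with $s$ letters $Q$ and $t$ letters $Q^T$ carries the factor $\zeta^{s-t}$, and $s+t\le g$. A nonzero term in the trace of a nonempty word comes from a cyclic sequence of $s+t$ edges. These edges form a forest, so their ends can be given integer heights that increase by one along each oriented edge. A step using $Q$ raises the height of the current tail by one, and a step using $Q^T$ lowers it by one. Since the sequence is cyclic, $s=t$. This proves the claim.

The polynomial $\det(I+\zeta Q)$ equals $1$ at $\zeta=0$. By the maximum modulus principle, $\det P_\zeta\ge1$ for some $\zeta$ with $|\zeta|=1$. Fix this $\zeta$. If $P_\zeta$ has $h$ eigenvalues below $\eta\in(0,1)$, then $\eta^h\Lambda^M\ge1$. Hence, for $2j\le g$,
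$$\dim\ker(I+Q)\le\operatorname{tr}(I-P_1/\Lambda)^j=\operatorname{tr}(I-P_\zeta/\Lambda)^j\le M\left(\frac{\log\Lambda}{\log(1/\eta)}+\Big(1-\frac\eta\Lambda\Big)^j\right).$$
Choose $\eta$ small, then $j$ large, and take $g=2j$. ∎

### 3.2 Pinning a maximal clique

Let $K$ be a maximal clique of $\operatorname{cl}(G)$ with $d+1\le|K|<n$, and put $U=V\setminus K$. Let $R_U(p)$ be the submatrix of $R(G,p)$ with rows $E_U$ and the $d|U|$ columns belonging to $U$.

Part (ii) below is a pinned version of the known relation between generic motions and stresses; compare Connelly [Co].

**Lemma 5.** *Let $p$ be generic.*

*(i) There is $\xi\in\ker R_U(p)$ with $\xi_u\ne0$ for every $u\in U$.*

*(ii) If $\xi\in\ker R_U(p)$ and $\omega^TR_U(p)=0$, then*
$$\sum_{u\in U:\ uv\in E}\omega_{uv}\,\xi_u=0\qquad\text{for every }v\in K. \tag{6}$$

*Proof.* (i) Fix $u\in U$. By maximality, $uv\notin\operatorname{cl}(G)$ for some $v\in K$. So some $\xi\in\ker R(G,p)$ has $\langle p_u-p_v,\xi_u-\xi_v\rangle\ne0$. Since $K$ is a clique of the closure, $\xi$ agrees on $K$ with an infinitesimal isometry. Subtracting this isometry gives an element of $\ker R_U(p)$ that is nonzero at $u$. A real vector space is not a finite union of proper subspaces, so one element works for all $u$.

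(ii) Let $p':V\to\mathbb R^d$ be arbitrary. Since $p$ is generic, for every real $t$ the matrix $R_U(p)+tR_U(p')=R_U(p+tp')$ has rank at most $h:=\operatorname{rank}R_U(p)$.

Choose bases in which $R_U(p)$ is the block matrix $\operatorname{diag}(I_h,0)$. Each $(h+1)$-minor bordering the identity block vanishes for all $t$. Its coefficient of $t$ is the corresponding entry of the lower right block of $R_U(p')$. So this block is zero, which means that $\omega^TR_U(p')\xi=0$.

If $p'$ is supported on $v\in K$, this identity reads $\langle p'_v,\sum_u\omega_{uv}\xi_u\rangle=0$. Since $p'_v$ is arbitrary, (6) follows. ∎

**Proposition 6.** *Assume (P1) and (P2), and let $n$ be large. If $\operatorname{cl}(G)$ has a clique of size at least $(1-\varepsilon_0^2/C)n$, then $G$ is rigid.*

*Proof.* Extend the clique to a maximal clique $K$, and suppose that $U=V\setminus K$ is nonempty. By (P2) and (5), $d|U|\le|E_U|\le\varepsilon_0n$. By Lemma 5(i), $R_U(p)$ has rank less than $d|U|$. So there is $\omega\ne0$ with $\omega^TR_U(p)=0$.

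Suppose that the support of $\omega$ has $h$ edges, $s$ vertices in $U$, and $t$ vertices in $K$. Its vertices in $U$ have degree at least $d+1\ge3$ in the support, because any $d$ edge directions at a vertex are linearly independent. Its vertices in $K$ have degree at least $2$, by (6) applied to the motion from Lemma 5(i).

No edge of $E_U$ has both ends in $K$. Hence $3s+2t\le2h$ and $2t\le h$, which give $6(s+t)\le5h$. As $h\le\varepsilon_0n$, this contradicts (P2). ∎

**Proposition 7.** *Assume (P1), (P3) and (P4), and fix $\gamma>0$. For large $n$, no maximal clique $K$ of $\operatorname{cl}(G)$ has $\gamma n\le|K|\le(1-\gamma)n$.*

*Proof.* Suppose that $K$ is such a clique. We will find more than $d|U|$ linearly independent vectors in the column space of $R_U(p)$, which is impossible.

*Step 1: constants.* Take $\delta$ from (P4). Applying (P4) to $K$ and to $U$ shows that at least $2\delta n-o(n)$ edges join them. Put $\beta=\delta^2/C$. Applying (P4) to complements gives $\eta\in(0,\beta/2]$ such that, for large $n$,
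$$|E_S|\ge d|S|+\eta n\qquad\text{whenever }\frac{\beta n}{2d}\le|S|\le(1-\gamma)n. \tag{7}$$
Fix $\varepsilon>0$ with $3\varepsilon<\delta$ and $(d+3)\varepsilon<\eta$.

*Step 2: a placement and a set of discarded edges.* Let $\Delta=\lceil C/\varepsilon\rceil$. By (P1), the vertices of degree greater than $\Delta$ meet at most $\varepsilon n$ edges.

Call a vertex $u$ *$L$-good* for $p$ if the following holds for every $d$ distinct neighbours $w_1,\dots,w_d$ of $u$. In the basis $(p_u-p_{w_i})_{i\le d}$, each vector $p_u-p_w$ with $uw\in E$ has all coordinates at most $L$ in absolute value.

Choose the points $p_v$ independently and uniformly from $[0,1]^d$. Then $p$ is almost surely generic. The probability that a vertex is not $L$-good depends only on its degree and on $L$, and tends to zero as $L\to\infty$. So there are $L\ge\Delta$, depending only on $d,\Delta,\varepsilon$, and a generic $p$ for which at most $\varepsilon n/\Delta$ vertices of degree at most $\Delta$ fail to be $L$-good. Fix this $p$. The closure, and hence $K$, does not depend on the choice.

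Take $g=g(L,\varepsilon)$ from Lemma 4. Let $X$ consist of all edges at vertices that have degree greater than $\Delta$ or are not $L$-good, together with one edge from each cycle of length at most $g$. By (P3), $|X|\le3\varepsilon n$ for large $n$.

*Step 3: extra vectors at the boundary.* Let $B$ be the set of vertices of $K$ that meet an edge of $E_U\setminus X$. At least $\delta n$ such edges meet $K$, so $|B|\ge\beta n$ by (5).

Take $\xi$ from Lemma 5(i). Choose a linear functional on $\mathbb R^d$ whose value $x_u$ at $\xi_u$ is nonzero for every $u\in U$. For $v\in B$, define $y_v\in\mathbb R^{E_U}$ to have entry $x_u$ on each edge $uv\in E_U$, and zero on edges not containing $v$. By (6), $y_v$ is orthogonal to the left kernel of $R_U(p)$. So it lies in the column space.

Among the edges of $E_U\setminus X$ at $v$, choose one, $e_v$, on which $|y_v|$ is largest. These edges are distinct for distinct $v$. Put $X'=\{e_v:v\in B\}$.

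*Step 4: an orientation.* For every $S\subseteq U$,
$$d|S|-|E_S\setminus(X\cup X')|\le|B|+3\varepsilon n-\eta n .$$
For $|S|\ge\beta n/(2d)$ this follows from (7). For smaller $S$, the left side is at most $\beta n/2\le|B|-\eta n$.

Apply the defect form of Hall's theorem to $d$ copies of each vertex of $U$. It assigns to the vertices $u\in U$ disjoint sets $O_u\subseteq E_U\setminus(X\cup X')$, each consisting of at most $d$ edges at $u$, with
$$\sum_{u\in U}|O_u|\ge d|U|-|B|+(\eta-3\varepsilon)n .$$
Orient the edges of $O_u$ away from $u$, and each $e_v$ away from $v$. This gives an oriented subgraph $\vec H$ of $G-X$ whose number of edges $M$ satisfies
$$d|U|+(\eta-3\varepsilon)n\le M\le dn .$$

*Step 5: the rank.* To each edge $e'$ of $\vec H$ we attach a vector $q_{e'}$ in the column space of $R_U(p)$, supported on edges at the tail of $e'$.

If $e'=e_v$, take $q_{e'}=y_v/y_v(e_v)$.

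If $e'\in O_u$, extend $O_u$ to a set of $d$ edges of $G$ at $u$. Their directions form a basis of $\mathbb R^d$. For each edge $uw$, let $q_{e'}(uw)$ be the $e'$-coordinate of $p_u-p_w$ in this basis. Then $q_{e'}$ is a linear combination of the $d$ columns belonging to $u$. The vertex $u$ is $L$-good, since it meets an edge outside $X$.

In both cases $q_{e'}$ equals $1$ on $e'$, and vanishes on the other edges of $\vec H$ with the same tail. It is at most $L$ in absolute value on the edges of $\vec H$ entering that tail.

So the matrix $(q_{e'}(e))_{e,e'\in\vec H}$ has the form $I+Q$ of Lemma 4. Therefore
$$d|U|\ge\operatorname{rank}R_U(p)\ge M-\varepsilon M\ge d|U|+(\eta-(d+3)\varepsilon)n>d|U|,$$
a contradiction. ∎

Propositions 6 and 7, together with (1), give the result we need.

**Corollary 8.** *Along any sequence of non-rigid graphs satisfying (P1)–(P4), the closure has $o(n^2)$ edges.*

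## 4. Random cores satisfy the conditions

Call a vertex *low* if its degree is $d+1$, and *high* otherwise.

### 4.1 Small sets

**Lemma 9.** *Let $2m/n\to r\in[2d,\infty)$, and let $G$ be uniform in $\mathcal G_{n,m}$. Then whp $G$ satisfies (P1) and (P2), with constants depending only on $d$ and $r$. For each fixed $g$, whp $G$ has at most $\sqrt n$ cycles of length at most $g$.*

*Proof.* Take $n$ independent copies of the variable $Y$ of Section 2, conditioned to have sum $2m$. By the local limit theorem, the conditioning event has probability asymptotic to $(2\pi n\sigma^2)^{-1/2}$. Use these variables as degrees, and pair the half-edges uniformly.

Each graph in $\mathcal G_{n,m}$ arises with the same probability, namely $z^{2m}/\big(f(z)^n(2m-1)!!\,\mathbb P(\sum Y_i=2m)\big)$. By (2), the outcome is simple with probability bounded away from zero. So it suffices to work in this pairing model.

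Since $\rho(z)/z$ is decreasing,
$$\frac{Dn\,\mathbb P(Y=d+1)}m=d\Big(1-\frac z{\rho(z)}\Big)\le\mu+o(1).$$
Fix $\theta\in(\mu,1)$ and a large constant $C$. By Chebyshev's inequality, the bounds
$$\sum_v3^{\deg v}\le Cn,\qquad D\cdot\#\{\text{low vertices}\}\le\theta m$$
fail with probability $O(1/n)$ before conditioning. Hence they hold whp after conditioning. Fix a degree sequence satisfying them. It satisfies (P1).

For $0<w\le1$, put
$$Z(w)=\sum_vw^{\mathbf 1[v\text{ is high}]}\sum_{i\ge2}\binom{\deg v}iw^{i-2}.$$
Then $Z(1)\le Cn$ and $Z(w)\le\theta m+wCn$.

Consider subgraphs of minimum degree at least $2$ that have $s$ vertices, at most $h$ of them high, and $t=s+\ell$ edges. Each possible set of $2t$ half-edges contributes at least $w^{h+2\ell}$ to $Z(w)^s/s!$. Such a set is paired within itself with probability
$$\prod_{i=1}^t\frac{2i-1}{2m-2i+1}\le\frac{t!}{(m-t)^t}.$$
So the expected number of these subgraphs is at most
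$$w^{-h-2\ell}\Big(\frac{Z(w)}{m-t}\Big)^s\Big(\frac t{m-t}\Big)^\ell. \tag{8}$$
With $w=1$ and $\ell=0$, this shows that the expected number of cycles of each fixed length is bounded. The assertion about cycles follows.

Fix $\theta'\in(\theta,1)$. Choose $w$ small and then $\varepsilon_1$ small, so that $\varepsilon_1\max(C^5,w^{-3})\le1/2$, and so that for large $n$
$$m-t\ge n\quad\text{and}\quad Z(w)\le\theta'(m-t)\qquad\text{whenever }t\le\varepsilon_1n .$$
Put $\varepsilon_0=\varepsilon_1^2/C$. By (5), sets of size at most $\varepsilon_0n$ span at most $\varepsilon_1n$ edges. Suppose now that the outcome is simple and violates (P2).

A minimal nonempty set with $e(S)\ge\frac65|S|$ induces a subgraph of minimum degree at least $2$ with $s\le5\ell$. By (8), used with weight $1$ in place of $w$, the expected number of such sets of size at most $\varepsilon_0n$ is at most
$$\sum_{\ell\ge1}5\ell\,\big(C^5\min\{6\ell/n,\varepsilon_1\}\big)^\ell .$$

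In a minimal set with $|E_S|<d|S|$, each vertex has at most $d-1$ neighbours outside $S$, and hence at least two inside. If $S$ contains $h$ high vertices, then $ds>|E_S|\ge(d+1)s+h-t$, so $\ell>h$. By (8), the expected number of such sets of size at most $\varepsilon_0n$ is at most
$$\sum_{s,\ell\ge1}(\theta')^s\big(w^{-3}\min\{(s+\ell)/n,\varepsilon_1\}\big)^\ell .$$

Both sums tend to zero by dominated convergence. ∎

### 4.2 Sets of linear size

To prove (P4), we realise the random graph as the core of a binomial random graph. In this subsection put $c=c_d$ and $a_*=\pi_{d+1}(\lambda)$. Then
$$ca_*=\lambda\alpha=\frac{\lambda^2}{2d}. \tag{9}$$

**Lemma 10.** *If $m=dn+o(n)$, there are $N\sim n/a_*$ and $q\sim c/N$ such that the core of $G(N,q)$ has exactly $n$ vertices and $m$ edges with probability $e^{-o(n)}$.*

*Proof.* By the results on cores quoted in Section 2, we can choose $N'\sim n/a_*$ and $q=c/N'$ so that the core of $G(N',q)$ whp has between $n$ and $n+o(n)$ vertices, and $dn+o(n)$ edges. Some pair $(k,\ell)$ of vertex and edge counts in this range has probability at least $(N')^{-3}$. With $h=N'-k$, this probability equals
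$$\binom{k+h}k\,|\mathcal G_{k,\ell}|\,q^\ell(1-q)^{\binom k2-\ell}\,P(k,h).$$
Here $P(k,h)$ is the probability that $G(k+h,q)$ has no nonempty vertex set $T$, disjoint from $[k]$, all of whose vertices have at least $d+1$ neighbours in $[k]\cup T$.

Replace $(k,\ell)$ by $(n,m)$, keeping $h$ and $q$ fixed. The factor $P(k,h)$ is nonincreasing in $k$, so it does not decrease. By (3), the product of the other factors changes by a factor $e^{o(n)}$. Take $N=n+h$. ∎

Let $\Gamma=G(N,q)$ with $qN\to c$, and write $\operatorname{ex}(S)=e(S)-d|S|$. Suppose that a nonempty set $A$ induces a subgraph of minimum degree at least $d+1$. Let $T(A)$ be obtained from $A$ by adding vertices with at least $d$ neighbours in the current set, for as long as possible. The *type* of $A$ is
$$(k,\ell,s,j)=\big(|A|,\ e(A),\ |T(A)|,\ \operatorname{ex}(T(A))-\operatorname{ex}(A)\big).$$
Note that $j\ge0$.

**Lemma 11.** *Suppose that $k/N\to a\in(0,a_*)$, $2\ell/k\to r\in[2d,\infty)$, $s/N\to y$, and $j=o(N)$. Then $\Gamma$ contains a set of type $(k,\ell,s,j)$ with probability at most $e^{-\Omega(N)}$.*

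*Proof.* The graph induced on $T(A)$ consists of the graph on $A$, the edges of a mantle, and $j$ further edges. Every vertex outside $T(A)$ has fewer than $d$ neighbours in it. With $h=\ell+d(s-k)+j$, the expected number of sets of the given type is therefore at most
$$\binom Ns\binom sk|\mathcal G_{k,\ell}|\,W(k,s)\binom{N^2}j\,q^h(1-q)^{\binom s2-h}\;\mathbb P(\operatorname{Bin}(s,q)<d)^{N-s}. \tag{10}$$

Since $j=o(N)$, we have $\binom{N^2}jq^j\le e^{o(N)}$. By (3),
$$|\mathcal G_{k,\ell}|\,q^\ell=\exp\Big(k\Big[\Phi(r)+\frac r2\log(ca)\Big]+o(N)\Big).$$
The derivative of the bracket in $r$ is $\frac12\log(car/z^2)$, where $\rho(z)=r$. The ratio $r/z^2$ is decreasing in $r$. So, by (9), for $r\ge2d$ the derivative is at most $\frac12\log(a/a_*)<0$. The bracket is thus at most its value at $r=2d$, which is $\log b+d\log(ca)$.

Put $x=a/y$ and $t=cy$. By (M2), the logarithm of (10), divided by $N$, is at most
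$$H(y)+yF(x)+dy\log t-\frac{yt}2+(1-y)\log(1-\pi_d(t))+o(1).$$
Nonnegativity of relative entropy gives $H(y)+(1-y)\log(1-\pi_d(t))\le-y\log\pi_d(t)$. So the last display is at most
$$y\big(F(x)-\psi(t)\big)+o(1),\qquad \psi(t)=\frac t2+\log\pi_d(t)-d\log t .$$

Using $\pi_d'(t)=\frac dt(\pi_d(t)-\pi_{d+1}(t))$, we get
$$\psi'(t)=\frac12-\frac d{\rho(t)}.$$
So $\psi$ has its unique minimum at $\lambda$. Since $\pi_d(\lambda)=e^{-\lambda}\lambda^d/(d!(1-\alpha))$, the minimum value is $\log\kappa$.

By (M3), $F(x)-\psi(t)\le0$, with equality only if $x=\alpha$ and $t=\lambda$. Equality would give $ca=\alpha\lambda=ca_*$, which is excluded. ∎

**Lemma 12.** *Let $m=dn+o(n)$, and let $G$ be uniform in $\mathcal G_{n,m}$. For every $\gamma>0$ there is $\delta>0$ such that whp $\operatorname{ex}(S)\le-\delta n$ for all $S$ with $\gamma n\le|S|\le(1-\gamma)n$.*

*Proof.* We may assume that $\gamma\le\varepsilon_0$. Suppose that no $\delta$ works. By Lemma 9, along a subsequence there are $\delta_n\to0$ such that the following event has probability at least $1/n$: the graph $G$ satisfies (P2), and it has a set $S$ with
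$$\gamma n\le|S|\le(1-\gamma)n,\qquad \operatorname{ex}(S)>-\delta_nn .$$
Take $\Gamma=G(N,q)$ from Lemma 10. With probability $e^{-o(n)}$, its core is such a graph $G$, up to relabelling. We work on this event.

Let $S^*$ maximise $\operatorname{ex}$ among subsets of $V(G)$ of size at least $\gamma n$. Starting from $S$ and from $S^*$, repeatedly delete vertices with at most $d$ neighbours in the current set. Such deletions do not decrease $\operatorname{ex}$. By (P2), every set of size $\lfloor\gamma n\rfloor$ has $\operatorname{ex}\le-\frac45\lfloor\gamma n\rfloor<-\delta_nn$. So the deletions stop at sets $A\subseteq S$ and $A^*\subseteq S^*$ of size at least $\gamma n$, each inducing minimum degree at least $d+1$. The set $A^*$ is again a maximiser.

Let $T$ be $T(A)$ or $T(A^*)$, computed in $\Gamma$. The core of $\Gamma[T]$ lies in $G$ and has at least $\gamma n$ vertices. Its value of $\operatorname{ex}$ is at least $\operatorname{ex}(T)$. Hence $\operatorname{ex}(T)\le\operatorname{ex}(A^*)$. The last coordinates $j$ and $j^*$ of the types of $A$ and $A^*$ therefore satisfy
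$$j^*=0,\qquad 0\le j\le\operatorname{ex}(A^*)+\delta_nn .$$

There are only polynomially many pairs of types, so some fixed pair occurs with probability $e^{-o(n)}$. Pass to a subsequence along which $k/N$, $2\ell/k$ and $s/N$ converge for both types. In both cases the limit of $k/N$ lies in $[\gamma a_*,a_*]$, and the limit of $2\ell/k$ is finite and at least $2d$.

Lemma 11, applied to $A^*$, forces $|A^*|=n-o(n)$. Hence $\operatorname{ex}(A^*)\le m-d|A^*|=o(n)$, and so $j=o(n)$. Since $|A|\le(1-\gamma)n$, Lemma 11 now shows that the type of $A$ is exponentially unlikely. This is a contradiction. ∎

## 5. Proofs of Theorem 2 and Corollary 3

*Proof of Theorem 2.* Write $\mathcal G=\mathcal G_{n,m}$. By Lemmas 9 and 12 and a diagonal argument, there are subfamilies $\mathcal G'\subseteq\mathcal G$ of size $(1-o(1))|\mathcal G|$ such that every sequence of graphs drawn from them satisfies (P1)–(P4).

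Let $\mathcal B$ consist of the graphs in $\mathcal G'$ that are neither rigid nor independent. It suffices to show that $|\mathcal B|=o(|\mathcal G|)$.

Fix $\eta\in(0,1/4)$ with $\sqrt{2C\eta}\le\varepsilon_0/4$. By Corollary 8, for large $n$ the closure of every $G\in\mathcal B$ has at most $\eta^2n^2$ edges. Call an ordered pair $(u,v)$ *movable* in $G$ if

* $uv$ lies in a circuit of $G$;
* $v$ is high;
* $u$ has degree at most $\eta n$ in $\operatorname{cl}(G)$.

We claim that each $G\in\mathcal B$ has at least $\varepsilon_0n/4$ movable pairs.

The high vertices have degree sum at least $2m-(d+1)n\ge n/2$. By (P1) and Cauchy–Schwarz, there are at least $n/(4C)$ of them. So every set $S$ of low vertices has $|E_S|\ge d|S|$: use (P2) if $|S|\le\varepsilon_0n$, and otherwise apply (P4) to the complement of $S$. Since $|E_S|=(d+1)|S|-e(S)$, this means that $e(S)\le|S|$.

Take a circuit of $G$, with $s$ vertices. It has at least $3s/2$ edges, so $s>\varepsilon_0n$ by (P2). At most $s$ of its edges join two low vertices. Hence at least $\varepsilon_0n/2$ of its edges have a high end. At most $2\eta n$ vertices have degree greater than $\eta n$ in the closure, and by (5) they meet at most $\varepsilon_0n/4$ edges of $G$. This proves the claim.

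Now count the quadruples $(G,u,v,w)$ in which $G\in\mathcal B$, the pair $(u,v)$ is movable, and $w\ne u$ is not adjacent to $u$ in $G$. There are at least $|\mathcal B|\cdot(\varepsilon_0n/4)\cdot(n/2)$ of them.

Each quadruple gives a graph $G'=G-uv+uw$, which lies in $\mathcal G$ because $v$ is high. There are at most $2m|\mathcal G|$ triples $(G',u,w)$. Since $uv$ lies in a circuit,
$$\operatorname{cl}(G)=\operatorname{cl}(G-uv)=\operatorname{cl}(G'-uw).$$
So the triple determines $\operatorname{cl}(G)$. This leaves at most $\eta n$ choices for $v$, and $v$ determines $G$. Therefore
$$|\mathcal B|\,\frac{\varepsilon_0n^2}8\le2m\,\eta n\,|\mathcal G| .$$
Thus $\limsup|\mathcal B|/|\mathcal G|\le16d\eta/\varepsilon_0$. Let $\eta\to0$. ∎

*Proof of Corollary 3.* Let $\Gamma=G(N,c/N)$, and let $G$ be its core. By Section 2 and Lemma 9, whp $G$ has $\Theta(N)$ vertices and satisfies (P1) and (P2). Peled [Pe, Theorem 1.2(2)] proved that whp $\operatorname{cl}(\Gamma)$ has a clique containing all but $o(N)$ vertices of the $((d+1)+d)$-core, and hence of $G$.

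Suppose that $u,v\in V(G)$ are nonadjacent and $uv\in\operatorname{cl}(\Gamma)$. Then $uv$ lies in a circuit of $\Gamma+uv$. The vertices of this circuit, together with $V(G)$, induce a subgraph of $\Gamma$ of minimum degree at least $d+1$. So the circuit lies in $G+uv$, and $uv\in\operatorname{cl}(G)$.

Thus $\operatorname{cl}(G)$ has a clique missing only $o(N)$ vertices, and $G$ is rigid by Proposition 6. Adding a vertex with at least $d$ neighbours preserves rigidity, so the $((d+1)+d)$-core is rigid too. ∎

## 6. Proof of Theorem 1

We first sharpen (M2) in the range that matters.

**Lemma 13.** *If $k/n\to x\in(1-1/d,1)$, then*
$$W(k,n)\sim\big(1-d(1-x)\big)\binom nd^{n-k}.$$

*Proof.* Let each of the vertices $k+1,\dots,n$ independently choose a uniform $d$-subset of $[n]$ as its set of out-neighbours. Count loops as cycles of length one. Then $W(k,n)/\binom nd^{n-k}$ is the probability that there is no directed cycle.

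Put $\theta=d(1-x)<1$, and let $X_j$ count directed cycles of length $j$. With $(\cdot)_j$ denoting a falling factorial,
$$\mathbb EX_j=\frac{(n-k)_j}j\Big(\frac dn\Big)^j\le\frac1j\Big(\frac{d(n-k)}n\Big)^j,\qquad \mathbb EX_j\to\frac{\theta^j}j .$$

A given digraph on $\{k+1,\dots,n\}$ with $h$ arcs is present with probability at most $(d/n)^h$, with equality if its out-degrees are at most one. A union of distinct directed cycles that are not pairwise vertex-disjoint has more arcs than vertices. Such unions therefore contribute $O(1/n)$ to each fixed joint factorial moment.

By the method of moments, for fixed $i$ the variables $X_1,\dots,X_i$ converge jointly to independent Poisson variables with means $\theta^j/j$. The bound on $\mathbb EX_j$ shows that $\sum_{j>i}\mathbb EX_j\to0$ as $i\to\infty$, uniformly for large $n$. Hence the probability of having no directed cycle tends to $\exp(-\sum_{j\ge1}\theta^j/j)=1-\theta$. ∎

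**Reduction to a sum.** For $d+2\le k\le n$, put
$$t_k=\binom nk\,|\mathcal G_{k,m_k}|\,W(k,n).$$
By (M1) and Theorem 2, the number of graphs in $\mathcal M_n$ with core size $k$ is at most $t_k$, and is $(1-o(1))t_k$ as $k\to\infty$.

Let $\mathcal T_n$ be the set of tight graphs on $[n]$. A tight graph on more than $d$ vertices has minimum degree at least $d$, and deleting a vertex of degree $d$ leaves a tight graph. Repeated deletion ends either at $K_d$ or at a core with $k$ vertices and $m_k$ edges. The deleted edges, directed away from the vertex deleted first, form a mantle. Hence
$$|\mathcal M_n|\le|\mathcal T_n|\le\binom ndW(d,n)+\sum_kt_k. \tag{11}$$

Fix a closed interval $I\subset(1-1/d,1)$ with $\alpha$ in its interior. By (3) and (M2), we have $t_k\le n^{dn}e^{nF(k/n)+o(n)}$ uniformly in $k$. Also $\binom ndW(d,n)=n^{dn}e^{nF(0)+o(n)}$. By (M3), this last term and all terms with $k/n\notin I$ contribute at most $\kappa^nn^{dn}e^{-\Omega(n)}$ to (11). It remains to evaluate $\sum_{k/n\in I}t_k$.

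**The core factor.** Apply (2) with $k$ vertices and $m_k$ edges. Its parameter satisfies $z=\lambda+O(1/k)$. The function $k\log f(z)-2m_k\log z$ is stationary at this $z$, so replacing $z$ by $\lambda$ changes its value by $O(1/k)$. Stirling's formula gives
$$(2m_k-1)!!\sim\sqrt2\,(2dk)^{m_k}e^{-dk}.$$
Recall that $b=(2d/e)^df(\lambda)/\lambda^{2d}$ and $\lambda^2/(2d)=\lambda\alpha$. With $\nu$ and $\sigma^2$ as in (4), we obtain
$$|\mathcal G_{k,m_k}|\sim\frac{(\lambda\alpha)^D\,e^{-\nu/2-\nu^2/4}}{\sqrt{\pi\sigma^2}}\;b^k\,k^{m_k-1/2}.$$

**The summand.** Uniformly for $x=k/n\in I$,
$$\binom nk\sim\frac{e^{nH(x)}}{\sqrt{2\pi nx(1-x)}},\qquad \binom nd^{n-k}\sim\Big(\frac{n^d}{d!}\Big)^{n-k}e^{-\binom d2(1-x)}.$$
Lemma 13 also holds uniformly on $I$, by compactness. Since $J=0$ on $I$, multiplying these estimates gives
$$t_k\sim n^{m_n-1}\,h(x)\,e^{nF(x)} \tag{12}$$
uniformly on $I$, where
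$$h(x)=\frac{1-d(1-x)}{\sqrt{2\pi x(1-x)}}\cdot\frac{(\lambda\alpha)^D}{x^{D+1/2}\sqrt{\pi\sigma^2}}\cdot\exp\Big(-\frac\nu2-\frac{\nu^2}4-\binom d2(1-x)\Big).$$

**Summation.** On $I$, the function $h$ is positive and continuous. The function $F$ is smooth there, has its unique maximum at $\alpha$, and satisfies
$$F''(\alpha)=\frac d\alpha-\frac1{\alpha(1-\alpha)}=-\frac{1-\mu}{\alpha(1-\alpha)}=-\frac1{\tau^2}.$$
Laplace's method gives
$$\sum_{k/n\in I}t_k\sim h(\alpha)\sqrt{2\pi\tau^2}\;\kappa^n\,n^{m_n-1/2}. \tag{13}$$
Using $\sigma^2=2d(1-\mu)$ and $2d\alpha=\lambda$, we find
$$h(\alpha)\sqrt{2\pi\tau^2}=\frac{\lambda^D}{\sqrt{\pi\lambda}}\exp\Big(-\frac\nu2-\frac{\nu^2}4-\frac{(d-1)\mu}2\Big).$$
Substituting $\nu=d+\lambda/2$ and $\mu=d-\lambda/2$ turns the exponent into $-3d^2/4-\lambda/2-\lambda^2/16$. So this constant is $C_d$.

By (M1) and Theorem 2, $|\mathcal M_n|$ is at least $1-o(1)$ times the sum in (13). By (11), $|\mathcal T_n|$ is at most $1+o(1)$ times that sum. This proves (a) and (b).

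For (c), divide (12) by (13). Uniformly for $k/n\in I$, the probability that the core has $k$ vertices is
$$\frac{1+o(1)}{\sqrt{2\pi\tau^2n}}\;e^{\,n(F(k/n)-F(\alpha))}.$$
Taylor's theorem gives the claimed estimate when $k-\alpha n=O(\sqrt n)$. The bound $F(x)-F(\alpha)\le-\Omega((x-\alpha)^2)$ on $I$ extends it to all $k/n\in I$. All other core sizes have exponentially small probability. ∎
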